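\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\vp{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\cV{\mathcal{V}}
\def\fc{\mathfrak{c}}
\def\fa{\mathfrak{a}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\title{The conformal scaling limit of dilute $O(n)$ maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider critical rigid $O(n)$ loop-decorated quadrangulations in the dilute phase, for $n\in(0,2)$. Their gaskets are $\alpha$-stable maps with $\alpha\in(3/2,2)$. We view such a quadrangulation as a Riemann surface and map it conformally onto the unit disk. As the perimeter goes to infinity, we prove that the counting measure on the vertices and the loops converge to a $\sqrt\kappa$-Liouville quantum gravity disk with an independent nested $\mathrm{CLE}_\kappa$, where $\kappa\in(8/3,4)$ and $n=-2\cos(4\pi/\kappa)$. The proof combines the peeling exploration with a compactness argument for extremal lengths. It uses no mating-of-trees bijection and no rate of convergence.
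\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Loop-decorated quadrangulations and stable maps}

A quadrangulation of perimeter $2p$ is a rooted planar map whose root face has degree $2p$ and whose other faces have degree $4$. Its boundary need not be simple. We decorate it with disjoint loops on the dual map, which avoid the root face and cross quadrangles through opposite sides. A configuration gets a weight $\mathsf g$ per empty quadrangle, $\mathsf h$ per crossed quadrangle and $n$ per loop. This is the rigid $O(n)$ model of \cite{BBG}. Let $W^{(p)}$ be the total weight and $\P^{(p)}$ the associated probability measure.

Throughout, we fix $n\in(0,2)$ and set
$$
a=2+\frac1\pi\arccos\frac n2,\qquad \theta=a-1,\qquad \alpha=a-\frac12,\qquad \kappa=\frac4\theta,\qquad\gamma=\sqrt\kappa .
$$
We take for $(\mathsf g,\mathsf h)$ the dilute critical point \cite{BBG,BuCh}, at which $W^{(p)}\sim C\,\mathsf h^{-p}p^{-a}$. Erasing the edges crossed by the outermost loops, and everything inside these loops, leaves the \emph{gasket}. It is a bipartite Boltzmann map with face weights $q_k=n\mathsf h^{2k}W^{(k)}+\mathsf g{\bf 1}_{k=2}$, hence an $\alpha$-stable map in the sense of \cite{LGM}. Given the gasket, the maps inside the outermost loops are independent, with law $\P^{(k)}$ for a loop of length $2k$.

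\subsection{Main results}

Let $\mathfrak M^{(\ell)}$ have law $\P^{(\ell)}$. We realize each quadrangle as a unit square and glue a flat cylinder of width $1/4$, the \emph{collar}, along the boundary contour. This gives a Riemann surface homeomorphic to the closed disk. Let $\Phi_\ell$ be the conformal map onto $\overline\D$ that sends three equally spaced boundary points, the first being at the root, to the cube roots of unity. Let $\mu_\ell$ be the image by $\Phi_\ell$ of the counting measure on the vertices, divided by its expected total mass.

We index the loops $\Lambda^\ell_{\bf u}$ by the Ulam tree. The boundary is $\Lambda^\ell_\varnothing$, and the children of a loop are the outermost loops inside it, ranked by decreasing length. Each loop runs through the middle of its squares. It is parametrized counterclockwise at constant speed by $\T=\R/\Z$. We compare parametrized loops in the uniform distance, up to rotations of $\T$.

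In the continuum, let $(\D,h)$ be a $\gamma$-quantum disk of unit boundary length \cite{DMS}, embedded by the same three-point rule, with area measure $\mu$ and length measure $\nu_h$. Let $(\Lambda_{\bf u})$ be an independent nested $\mathrm{CLE}_\kappa$ \cite{Sh,SW} together with $\partial\D$. Its loops are ranked and parametrized by quantum length.

\begin{theorem}\label{main}
For the weak topology on measures and the product topology on loops,
$$
\left(\mu_\ell,\ \Big(\frac{|\Lambda^\ell_{\bf u}|}{2\ell},\ \Phi_\ell\circ\Lambda^\ell_{\bf u}\Big)_{\bf u}\right)
\ \mathop{\longrightarrow}\limits_{\ell\to\infty}^{(\mathrm d)}\
\left(\frac{\mu}{\E\mu(\D)},\ \big(\nu_h(\Lambda_{\bf u}),\ \Lambda_{\bf u}\big)_{\bf u}\right).
$$
\end{theorem}

In particular, the large faces of the gasket become the outermost loops of a $\mathrm{CLE}_\kappa$. The coordinate ${\bf u}=\varnothing$ gives a statement which does not refer to an embedding.

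\begin{corollary}
Let $I,J\subset\T$ be disjoint closed arcs of positive length. The extremal distance between the corresponding boundary arcs of $\mathfrak M^{(\ell)}$ converges in law, without rescaling, to the same quantity for the quantum disk.
\end{corollary}

\subsection{Discussion}

The convergence of $O(n)$ maps to CLE on Liouville quantum gravity is a well-known conjecture, see \cite[Conjecture 2.1]{HL} for one formulation. Kammerer recalls it in his study of large $3/2$-stable maps \cite{Kam}, which is our starting point, and pursues it in \cite{KamCLE}. Several intrinsic observables are known to converge: the perimeters along the peeling exploration \cite{BBCK,Budd}, the lengths of the nested loops \cite{CCM}, the volume \cite{ADH} and the metric of the gasket \cite{CMR}. Miller, Sheffield and Werner \cite{MSW} found the continuum counterpart of the peeling exploration. None of these results controls the conformal structure of the map.

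Convergence under a conformal embedding is known for mated-CRT maps \cite{GMS}, uniform triangulations \cite{HS} and tree-weighted maps \cite{HY}. For Fortuin--Kasteleyn maps it is the subject of the recent preprints \cite{OA1,OA2}. All these models have a mating-of-trees encoding, and their interfaces correspond to $\kappa\ge4$. To our knowledge, Theorem \ref{main} is the first such result for a loop model in the dilute phase.

We do not treat the dense phase, nor the case $n=2$ raised in \cite{Kam}. The inequality $\theta>1$ is essential in Section \ref{sec:arches}.

\subsection{Ideas of the proof}

We couple the peeling exploration with its continuum counterpart. This matches the macroscopic pieces of the two surfaces, but says nothing yet about extremal lengths. We measure those by a single number $K$, a high quantile of the extremal length of a half-annulus at the boundary, maximized over all smaller scales. We then show that functions of Dirichlet energy $O(1/K)$ on the map converge to Sobolev functions on $\D$.

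Near a typical point, a Sobolev function is almost affine. For the functions that we consider, a non-conformal derivative would single out a direction that can be read inside each small loop. These directions are asymptotically uncorrelated and isotropic, so this cannot happen. We use the argument twice. The first use shows that $K$ is bounded, and the second shows that the limit of $\Phi_\ell$ is holomorphic.

Some ingredients are adapted from other works. Independence across nested annuli is used as in \cite{MQ}. The chaining along boundaries follows \cite{JS}. Ruling out a Beltrami coefficient by symmetry is the idea of \cite{IM}. The proof of Lemma \ref{dist}(i) follows \cite{GM}, and re-rooting at a large face is used in \cite{Kam}.

\paragraph{Conventions.} We fix a small $\delta>0$. The letters $c,C$ denote positive constants. When they appear in an exponent, they are deterministic and do not depend on $\delta$. Thus $\vp^{c-C\delta}$ is a positive power of $\vp$. Multiplicative constants in almost sure bounds may be random. ``With high probability'' (w.h.p.) refers to the limit $\ell\to\infty$ followed by $\vp\to0$. We write $\cE(u;A)$ for the Dirichlet energy of $u$ on $A$.

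\section{The peeling exploration and its scaling limit}

\subsection{The discrete exploration}

A \emph{disk} of size $p$ is a sample of $\P^{(p)}$. Mark two boundary corners, the tip and the target. Let $L,R$ be the numbers of edges between them on the left and on the right. A peeling step deletes from the gasket the boundary edge next to the tip, on the right or on the left according to a fair coin. If this edge is not a bridge, a face is discovered and the tip moves to the other end of the edge. If it is a bridge, the component without the target is cut off, and the tip is put where the bridge was attached.

Set $w(p)=\mathsf h^pW^{(p)}$, $\nu(k)=q_{k+1}\mathsf h^{-k}$ and $\nu(-k-1)=2\mathsf h\,w(k)$ for $k\ge0$. Then $\nu$ is a centred probability measure, with $\nu(-k)\sim Ck^{-a}$ and $\nu(k)\sim\frac n2\nu(-k)$. Consider the \emph{free walk}, whose increments for a step on the right are
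$$
(2k+1,-1),\quad(-2k-1,-1),\quad(0,-2k-2)\qquad\text{with probabilities}\qquad \nu(k),\quad\tfrac12\nu(-k-1),\quad\tfrac12\nu(-k-1),
$$
and symmetrically on the left. By Tutte's equation, $(L,R)$ is the free walk, killed outside the quadrant and weighted by the ratio of the current and initial values of $w((L+R)/2)$. At a stopping time, the cut-off components, the insides of the discovered loops and the unexplored part are independent disks given their sizes. See \cite{StFlour,Budd}.

The \emph{level} of a point of the left boundary is its distance to the target along the boundary. The point keeps this level until $L$ goes below it. The same holds on the right.

\subsection{The continuum exploration}

Take a quantum disk with an independent nested $\mathrm{CLE}_\kappa$ and two marked boundary points. The symmetric conformal percolation interface of \cite{MSW17} is a continuous curve $\eta$ between these points, which discovers the outermost loops that it hits. Parametrize it by quantum natural time. Let $D_t$ be the unexplored domain, with boundary lengths $L_t,R_t$. We use the following results of \cite{MSW17} and \cite[Sections 4--5, notably Proposition 5.1]{MSW}.
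\begin{itemize}
\item The exploration is conformally invariant and Markov. Explorations with different targets agree until the targets are separated.
\item Before the target is reached, $(L,R)$ is a pair of independent centred $\theta$-stable processes with L\'evy measure proportional to $(\frac n2{\bf 1}_{y>0}+{\bf 1}_{y<0})|y|^{-a}dy$, killed outside the quadrant and weighted by $((L_t+R_t)/(L_0+R_0))^{-a}$. Positive jumps are loops and negative jumps are cut-off domains. Levels behave as in the discrete setting.
\item At a stopping time of $(L,R)$, these surfaces and $D_t$ are independent CLE-decorated quantum disks, given their boundary lengths.
\end{itemize}
After a linear time change, $(L,R)$ is thus the scaling limit of the discrete process.

In both settings, a \emph{stage} is the exploration of a disk of boundary length $x$ from its root to the opposite point, stopped when $L$ or $R$ leaves $(x/4,x)$. Its children are of two kinds: the insides of the discovered loops, and the \emph{pieces}, which are the cut-off parts and the part left unexplored. We root each child uniformly and iterate. This gives a tree of \emph{nodes} $v$. In the continuum, $v$ is a domain with boundary length $x_v$ and boundary curve $z_v:\T\to\overline\D$. The \emph{generation} of a loop is its nesting depth. We use the same letter $\fc$ for a loop and its inside.

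The harmonic functions $h^\downarrow,h^\uparrow$ of $\nu$ give two additive martingales for the peeling exploration, in which a component of size $p$ has weight of order $p^\alpha$ or $p^{\alpha+1}$ \cite{BBCK}. They show that $\sup_t(L_t+R_t)$ has a polynomial tail. Together with Fatou's lemma and convexity, and with \cite{CCM} for the loops, they give for a disk of unit length and $q\in(\alpha,\alpha+1)$
\begin{equation}\label{sums}
\E\sum_{\text{pieces of a stage}}x_v^q<1,\qquad \E\sum_{\text{domains cut off by }\eta}x_v^q\le1,\qquad \E\sum_{\text{outermost loops}}x_{\fc}^q<\infty .
\end{equation}
Note that $2\in(\alpha,\alpha+1)$. Since areas scale like $x^2$, every loop is eventually discovered.

\subsection{Coupling}\label{sec:coupling}

From now on, discrete lengths are divided by $2\ell$ when compared with continuum ones. If $p/(\ell x)\to1$ and $p\to\infty$, we can couple the stages of the two disks so that the rescaled processes are close in probability. We can also ensure that the $j$-th largest loop has size exactly $\lceil\ell x_\fc\rceil$ with probability tending to one, for each $j$. Indeed, before weighting, the macroscopic jumps are asymptotically independent of the rest of the path. Their rounded sizes can be matched in total variation because $\nu(k)\sim Ck^{-a}$, and the weights converge.

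Choose such a coupling for each pair $(p,\ell x)$ and use it to sample the discrete stage from the continuum one. Pair the children of each kind by rank, use the same uniform variables for their new roots, and iterate. We make one exception. We fix an integer $\bar k$, and fill the discrete loops of generation $\bar k$ independently of the continuum. The resulting map has law $\P^{(\ell)}$. Moreover:
\begin{enumerate}[(L)]
\item For $k\le\bar k$, the maps inside any finite set of loops of generation $k$ coincide, with probability tending to one, with independent samples of a single kernel applied to the decorated quantum surfaces inside these loops.
\end{enumerate}

\paragraph{Blocks.} For a dyadic number $\vp$, we cut a stage into \emph{blocks} $[\tau_i,\tau_{i+1}]$. Here $\tau_{i+1}$ is the first time at which $L$ or $R$ differs by more than $\vp$ from its value at $\tau_i$, or the end of the stage. The last jump of a block is \emph{large} if it exceeds $4\vp$. We attach \emph{sides} to each block.
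\begin{itemize}
\item If the last jump is not large, the sides are the arcs of $\partial D_{\tau_i}$ and $\partial D_{\tau_{i+1}}$ above the levels $L_{\tau_i}-6\vp$ and $R_{\tau_i}-6\vp$.
\item If it is large, we use the levels $L_{\tau_i}-2\vp$ and $R_{\tau_i}-2\vp$. The sides are the arc of $\partial D_{\tau_i}$ above them, and the left and right arcs above them just before the jump. Each of the last two lies on the boundary of $D_{\tau_{i+1}}$ or of the piece just cut off.
\end{itemize}
Every side has length of order $\vp$ and lies on the boundary of a disk. The later sides share an arc of length $\vp$ with the first one. For the free process the blocks are i.i.d., and w.h.p.\ there are at most $\vp^{-2}$ of them.

\subsection{Distances in the gasket}

We use the graph distance in the gasket only to bound the overlap between regions found by different explorations. A random size is \emph{spread} if, outside an event of arbitrarily small probability, it lies in $[\ell/C,C\ell]$ and takes each value with probability at most $C/\ell$. The size of a macroscopic jump is spread, and so is the size of the unexplored part just after it.

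\begin{lemma}\label{dist}
The gasket of a disk of size $p$ has the following properties.
\begin{enumerate}[(i)]
\item A given boundary arc of $r$ edges has diameter more than $t\sqrt r$ with probability at most $C_mt^{-m}$, for every $m$.
\item Take $N$ boundary vertices with spacing $r$. The probability that more than $t^3$ of them are within distance $t\sqrt r$ of one of them is at most $CN^2e^{-ct}$.
\item The variables $\diam/\sqrt p$ and $p^\alpha/\#\mathrm{Vertices}$ are tight.
\item With probability tending to one as $p\to\infty$ and then $s\to0$, every ball of radius $s\sqrt p$ has at most $s^{2\alpha-\delta}p^\alpha$ vertices.
\item If $p$ is spread, boundary vertices at distance $o(\sqrt p)$ are $o(p)$ apart along the boundary. Moreover, the gasket re-rooted at a face of macroscopic degree is contiguous to a gasket of spread size.
\end{enumerate}
\end{lemma}

\begin{proof}
Bias the gasket by its number of vertices and mark a uniform vertex. The distances $b_i$ from this vertex to the boundary vertices form a shifted simple random walk bridge. The leftmost geodesics from two consecutive corners merge at distance $b_i-Z_i$ from the marked vertex. Given $b$, the $Z_i$ vanish on up steps and are i.i.d.\ on down steps \cite{BDG,BG}. By \cite{LGM}, (iii) holds for the biased law, so $\P(Z_i>r)\le Cr^{-2}$. The number of vertices is one plus a sum of $p$ i.i.d.\ positive variables attracted to a $1/\alpha$-stable law. Hence the unbiased law has a density bounded in $L^2$, and we may prove (i)--(iii) under the biased law.

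For (i), cut the arc at the edges with $Z_i>\sqrt r$. Their number is binomial with bounded mean. Between two cuts, distances are at most $2\sqrt r$ plus twice the oscillation of $b$.

For (ii), put $\rho=t\sqrt r$. If the $i$-th and $j$-th vertices are within distance $\rho$, then $b_j\le b_i+\rho$. Also $b\ge b_i-\rho$ on one of the two arcs between them, since otherwise two geodesics to the marked vertex would separate them. After each visit to $[b_i-\rho,b_i+\rho]$, a simple random walk goes below $b_i-\rho$ within $\rho^2$ steps with probability at least $c$. Each half of the bridge has a bounded density with respect to the walk, and (ii) follows.

By \cite{CMR}, Boltzmann maps with weights $(q_k)$ and $N$ vertices converge, with their measure and the contours of their large faces, to the $\alpha$-stable carpet. The faces of this space are simple curves, and its balls of radius $s$ have volume $O(s^{2\alpha-\delta})$ uniformly in their centre. The Boltzmann weight of a map does not depend on its root, and $\nu(k)$ and $\nu(-k)$ are of order $k^{-a}$. So a gasket of spread size is contiguous to a mixture over $N\asymp\ell^\alpha$ of these maps, rooted on a macroscopic face. This gives (v), and also (iv) for spread sizes. Finally, since $\theta>1$, the size of the unexplored part of such a disk hits a prescribed value $p\asymp\ell$ with probability bounded below. As (iv) passes to subgraphs, it holds for every $p$.
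\end{proof}

\begin{lemma}\label{tips}
In a given stage, w.h.p., each ball of the gasket of radius $\vp^{1/2-2\delta}\sqrt\ell$ is visited by the tip during at most $\vp^{-C\delta}$ blocks.
\end{lemma}

\begin{proof}
The following events fail with probability $O(\vp^m)$ for every $m$, under the free law. The tips at the two ends of a block are within distance $\vp^{1/2-\delta}\sqrt\ell$, by Lemma \ref{dist}(i) applied to its sides. Each block meets at most $\vp^{-\delta}$ blocks of scale $\vp/2$. Among any $\vp^{-\delta}$ consecutive blocks, one ends by cutting off a piece with at least $c(\vp\ell)^\alpha$ gasket vertices and diameter at most $C\sqrt{\vp\ell}$, by Lemma \ref{dist}(iii).

Chaining the first two events down to the lattice scale shows that the tip moves by at most $\vp^{1/2-C\delta}\sqrt\ell$ during a block. So, if $M$ blocks visit the ball, the concentric ball of radius $\vp^{1/2-C\delta}\sqrt\ell$ contains at least $c(M\vp^\delta-2)(\vp\ell)^\alpha$ vertices. We conclude with Lemma \ref{dist}(iv).
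\end{proof}

\section{Estimates in the continuum}

\subsection{Regularity of the boundaries}

Let $D$ be a quantum disk of boundary length $x$ and let $z\in D$. Write $\omega_z$ for the harmonic measure and $|I|$ for the length of an arc divided by $x$. For a fixed $c_0>0$, let $H(D,z)\ge1$ be the least constant such that $\omega_z(I)\le H|I|^{c_0}$ and $|I|\le H\omega_z(I)^{c_0}$ for all arcs $I$. Put $\widetilde H=H/(x\wedge1)$. We use three standard facts.
\begin{enumerate}[(F1)]
\item We have $h=h^0+\mathfrak h$, where $h^0$ is a zero-boundary Gaussian free field and $\mathfrak h$ is an independent harmonic function. Almost surely $\mu(B(z,r))\ge cr^C$ whenever $B(z,2r)\subset\D$, and $\mu(B(z,r))\le Cr^c$ on compact sets. The total area has a finite mean and all negative moments \cite{DS,AG}.
\item For $c_0$ small, $\E\int_\D H(\D,z)^{c_0}\mu(dz)<\infty$. Indeed, seen from a $\mu$-typical point, the length measure is a normalized boundary chaos weighted by a negative power of its mass \cite{Ce,ARS}, and the usual moment bounds apply. We take $c_0<2-\alpha$.
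\item For the outermost loop around $0$, the inverses of its distances to $0$ and to $\partial\D$ have polynomial tails \cite{SSW,MWW}.
\end{enumerate}
Let $d_k(z)$ be the distance from $z$ to the complement of the insides of the loops of generation $k$. By (F3) and Koebe's theorem, $\Leb\{d_k<r\}\le C_kr^c$ almost surely.

For a boundary arc $I$ of a quantum disk $D\subset\D$, cut $I$ into $2^j$ arcs $J$ of equal quantum length for each $j\ge0$. Using Euclidean diameters, set
$$
\cV(I)=\sum_{j\ge0}2^{2\delta j}\sum_J\diam(J)^2,\qquad \cV(D)=\cV(\partial D).
$$

\begin{lemma}\label{whitney}
There is a universal $c_*>0$ such that $\cV(I)\le C\int_{\{\omega_z(I)\ge c_*\}}H(D,z)^{C\delta}\,dz$.
\end{lemma}

\begin{proof}
Let $f:\D\to D$ be conformal and send three equal arcs to arcs of equal quantum length. If $z=f(w)$, each of these has harmonic measure at least $cH^{-C}$ from $z$, so $1-|w|\ge cH^{-C}$. Join the points of $f^{-1}(J)$ by chains of Whitney squares in the Carleson box of this arc. Koebe's theorem and the Cauchy--Schwarz inequality give
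$$\diam(J)^2\le C\int_{\{\omega_z(J)\ge c_*\}}\log^2(2H)\,dz .$$
A given $z$ satisfies $\omega_z(J)\ge c_*$ for at most $1/c_*$ arcs $J$ of each level $j$, and only if $2^j\le CH^C$. Sum over $J$ and $j$.
\end{proof}

\begin{lemma}\label{nodes}
Fix $k$ and consider the nodes $v$ which are not strictly inside a loop of generation $k$. Almost surely, for all of them,
$$
\widetilde H(v,z)\le C\,d_k(z)^{-C}\quad(z\in v),\qquad\qquad (1+x_v^{-\delta})\,\cV(v)\le C\int_v d_k(z)^{-C\delta}dz .
$$
Those with $x_v\le\vp$ cover an area at most $C\vp^c$. Those contained in a given compact subset of $\D$ satisfy $\cV(v)\le Cx_v^{-C\delta}\Leb(v)$.
\end{lemma}

\begin{proof}
By \eqref{sums} and (F2), $\sum_v\int_v\widetilde H^{c_0}d\mu$ has a finite mean. The function $\widetilde H(v,\cdot)$ varies by a bounded factor on $B(z,d_k(z)/2)$, so (F1) gives the first bound. The second follows from Lemma \ref{whitney} and $\widetilde H\ge1/x_v$, and so does the area bound. By H\"older's inequality, $\diam(v)^2\le\cV(v)\le C\Leb(v)^{1-C\delta}$. By (F1) and the Borel--Cantelli lemma, $cx_v^3\le\mu(v)\le C\diam(v)^c$. This gives the last claim.
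\end{proof}

\begin{lemma}\label{sides}
In a given stage, w.h.p., the sum of $\cV(I)$ over the sides $I$ of all blocks is at most $\vp^c$.
\end{lemma}

\begin{proof}
Let $k$ be the generation of the loops that the stage discovers, and write $d=d_k$. Let $M(z)$ be the number of sides of harmonic measure at least $c_*$ from $z$, each in its own disk. There are at most $\vp^{-2}$ blocks, so the previous proof gives $H\le\vp^{-C}d^{-C}$ in all these disks w.h.p. By Lemma \ref{whitney}, the sum is at most $\vp^{-C\delta}\int M\,d^{-C\delta}$. By H\"older's inequality, it suffices to prove that w.h.p.
\begin{equation}\label{twobounds}
\int M^4\le\vp^{-C\delta}\qquad\text{and}\qquad\Leb\{M>0\}\le\vp^c .
\end{equation}

Fix $z$. Let $\sigma_0=0$, and let $\sigma_{j+1}$ be the first time at which the boundary created since $\sigma_j$ has harmonic measure at least $c_*/2$ from $z$. We stop when $z$ leaves the unexplored domain. By the conformal Markov property and target invariance, the logarithm of the conformal radius at $z$ decreases by i.i.d.\ positive amounts between these times. Their number is therefore at most $C\log(2/d(z))$ plus a variable with exponential tails.

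A side counted in $M(z)$ between $\sigma_j$ and $\sigma_{j+1}$ meets a window of levels $[y,y+\vp]$, with $y\in\vp\Z$, which had harmonic measure at least $c$ at time $\sigma_j$ and has not been entirely swallowed since. There are boundedly many such windows. Each block that starts less than $C\vp$ above level $y$ has probability at least $c$ of going below $y$. So w.h.p.\ no window accounts for more than $\vp^{-\delta}$ blocks. This proves the first bound in \eqref{twobounds}.

For the second, continue $\eta$ up to its target. Let $v_t$ be the domain removed at a jump time $t$, and set
$$
\Xi=\sum_t\Big(\int_{v_t}\widetilde H^{c_0}d\mu+\mu(v_t)\int_{D_t}\widetilde H^{c_0}d\mu\Big).
$$
By \eqref{sums}, (F2) and the tail of $\sup(L+R)$, this variable has a polynomial tail. Let $c_1>0$ be small. Consider the first endpoint of a block at which the domain containing $z$ has an arc of length $O(\vp)$ and harmonic measure at least $c_*$, while $z$ is at distance at least $\vp^{c_1}$ from its boundary. Then $\widetilde H\ge c\vp^{-c_0}$ near $z$.

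If $z$ has not just been cut off, condition on $h$ and on the past, and uniformize the domain at $z$. With probability at least $c$, the exploration towards $z$ removes a domain containing a ball of radius $c$ before leaving the $c_*/100$-neighbourhood of the tip. Until then, a sub-arc of our arc keeps harmonic measure at least $c_*/4$. If $z$ is separated from the target in the meantime, we use the first term of $\Xi$. Otherwise we use the second. In all cases (F1) gives $\Xi\ge c\vp^{Cc_1-c_0^2}$.

For $c_1$ small, this shows that $\P(M(z)>0,\ d(z)\ge\vp^{c_1})\le C\vp^c$, on the event that the constant in (F1) is bounded below. That event depends only on $h$. Integrating over $z$ ends the proof.
\end{proof}

\subsection{The loops around a Lebesgue-typical point}

Let $\fc_k(z)$ be the loop of generation $k$ around $z$. A \emph{marking} attaches to each loop of a given generation an independent random mark, by a single kernel applied to the decorated quantum surface inside it.

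\begin{lemma}\label{typical}
\begin{enumerate}[(i)]
\item There is $c>0$ such that $\int_AH(\fc_k(z),z)^c\,dz$ is tight in $k$, for every compact $A\subset\D$.
\item Fix $z$ and map $\fc_{k-1}(z)$ conformally onto $\D$, with $z$ sent to $0$. This map has tight distortion on $\fc_k(z)$. In this chart, the laws of the loops and of the field modulo constants near the closure of $\fc_k(z)$ are uniformly absolutely continuous with respect to the law for $k=1$.
\item Suppose that a mark is bad with probability at most $\epsilon$ for a quantum disk of any length $x\le1$. Then the probability that $\fc_k(z)$ has length at most $1$ and a bad mark tends to $0$ with $\epsilon$, uniformly in $k$ and in the marking.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\E\sum x_\fc^2=1$ in each generation, since the loops carry all the area. So (F2) gives $\E\,\mu\{z:H(\fc_k(z),z)>t\}\le Ct^{-c_0}$. Restrict to the event that $\mathfrak h$ is bounded by a constant on $A$. Let $G_z$ be the Green function and let $\P_z$ be the law under which $h$ is replaced by $h+\gamma G_z$. By Girsanov's theorem, $\int_A\P_z(H>t)\,dz\le Ct^{-c_0}$.

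Given the loops, $H$ depends only on the field near the curve $\partial\fc_k(z)$, modulo constants. There, $G_z$ agrees up to a constant with a truncation of itself, whose squared Cameron--Martin norm is at most $S+1$. Here $S$ is the oscillation of $G_z$ on the curve. Hence
$$\P(H>t\mid\text{loops})\le Ce^{CS}\,\P_z(H>t\mid\text{loops})^{1/2}.$$
By (F3) and Koebe's theorem, $S$ has exponential tails uniformly in $k$. Thus $\int_A\P(H>t)\,dz\le Ct^{-c}$.

(ii) In the chart, the loops form a CLE in $\D$. The field is a zero-boundary field plus an independent harmonic function $\mathfrak h_k$. By Koebe's theorem, the distortion is tight, and $\mathfrak h_k-\mathfrak h_k(0)$ is tight for the local uniform topology. Apply the Cameron--Martin theorem.

(iii) Conditionally on $\mathfrak h_k$, the same argument reduces the problem to the field $h^0+y$, for a constant $y$. For this field, the law of the normalized surface together with $\log x-\gamma y/2$ does not depend on $y$. It is absolutely continuous with respect to the product of the law of a quantum disk and Lebesgue measure, because this holds for each outermost loop of $(\D,h)$. The claim follows.
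\end{proof}

Let $\mathcal X$ be the set of non-decreasing maps $\chi:[0,1]\to[0,1]$ that send each third of $[0,1]$ into itself. It is compact in $L^1$. For a counterclockwise Jordan curve $\lambda:\T\to\mathbb C$ and $\chi\in\mathcal X$, put for $j\ge1$
$$
a_j=\int_0^1\lambda(\chi(s))e^{2i\pi js}ds,\qquad b_j=\int_0^1\overline{\lambda(\chi(s))}e^{2i\pi js}ds,\qquad
\xi(\lambda,\chi)=-\frac{\sum_j2^{-j}a_j\overline{b_j}}{\sum_j2^{-j}(|a_j|^2+|b_j|^2)} .
$$
The denominator is positive, since $\lambda\circ\chi$ is not constant. So $\xi$ is bounded and continuous. It is invariant under translations and dilations of $\lambda$, and a rotation by $\phi$ multiplies it by $e^{2i\phi}$. Moreover,
\begin{equation}\label{xi}
Aa_j+Bb_j=0\text{ for all }j,\quad(A,B)\ne(0,0)\qquad\Longrightarrow\qquad \xi=\frac{B\bar A}{|A|^2+|B|^2}\quad\text{and}\quad A\neq0 .
\end{equation}
Indeed, if $A=0$ then $\overline{\lambda\circ\chi}$ is the boundary value of a bounded holomorphic function. Such a function has no jumps, by Lindel\"of's theorem. It would then be continuous with winding number $-1$, which is impossible.

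\begin{lemma}\label{isotropy}
Mark each loop $\fc$ of generation $k$ with a root and an element $\chi_\fc\in\mathcal X$. Set $\xi_k=\xi(z_\fc,\chi_\fc)$ on $\fc$. For every Borel set $A\subset\D$, $\int_A\xi_k\to0$ in $L^2$ as $k\to\infty$, uniformly in the marking.
\end{lemma}

\begin{proof}
It suffices to show that $\E[\xi_k(z)\overline{\xi_k(z')}]\to0$ for $z\ne z'$. Take $j$ so large that $z'\notin\fc_j(z)$ with probability close to one. Condition on the loops, the field and the marks outside $\fc_j(z)$, and uniformize this loop at $z$. The field is a zero-boundary field plus a harmonic function. On a small ball around $0$, replacing that function by its value at $0$ changes the law by a small amount in total variation. The law is then invariant under rotations. As $k\to\infty$, the loop $\fc_k(z)$ lies in this ball, its shape is tight, and the chart is asymptotically linear on it. So the conditional mean of $\xi_k(z)$ tends to $0$.
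\end{proof}

\section{Extremal lengths near the boundary}\label{sec:arches}

A piece of a map does not come with a collar, but it comes with a part of one. The \emph{flap} of a boundary edge is the rectangle of the collar over the middle half of that edge. For a piece or an unexplored part, the flaps embed in the adjacent squares of the whole surface. Along a loop, the whole collar embeds, on either side.

\subsection{Rounds}

Let $\mathsf A$ be a boundary arc of $r$ edges, far from the target. An \emph{attempt} puts the tip at the left end of what remains of $\mathsf A$, and performs $\lceil r^\theta\rceil$ peeling steps. A \emph{round} repeats attempts until $\mathsf A$ and the next edge on its right have left the boundary. Let $D'$ be the part which is then unexplored. Let $\cR$ be the union of the faces that were discovered or cut off, and of the flaps of the edges that left the boundary. Let $X$ be the extremal length of the paths in $\cR$ that join the outer side of a flap on the left of $\mathsf A$ to the outer side of a flap on its right.

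A \emph{free round} is driven by the free walk. Each attempt then ends the round with probability at least $c$. Let $\Delta$ be the sum over the attempts of the maximal displacements of $L$ and $R$, and put $r'=4(r+\Delta)$. Then $r'/r$ has bounded moments of every order less than $\theta$. We fix $b\in(1,\theta)$, and then $p_0>0$ such that
\begin{equation}\label{contraction}
\E\big[(r'/r)^b\,;\,\mathcal B\big]\le\tfrac12\qquad\text{whenever }\P(\mathcal B)\le2p_0 .
\end{equation}

If $\ell/r$ is a large constant, a round in a disk of size $\ell$ is close to a free round in total variation. It converges to a finite succession of continuum explorations, and we may use it in place of the first stage. Lemmas \ref{tips}, \ref{nodes} and \ref{sides} apply to it without change. By averaging, we can choose $\ell$ so that the boundary is asymptotically simple, in the sense of Lemma \ref{dist}(v).

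\begin{lemma}\label{separation}
In this coupling, the closed arc $\mathsf A$ is at positive distance from the continuum domain $D'$. Boundary vertices of the unexplored parts whose continuum positions stay away from $D'$ are at graph distance at least of order $\sqrt\ell$ from the discrete $D'$. Finally, $\P(X=\infty)\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Loops do not touch $\partial\D$. So a point of $\mathsf A$ in the closure of $D'$ is visited by $\eta$ at a time $t$ when $R$ is at its running infimum, and stays on the boundary until the end of that attempt. If it stays on the right, it is the starting point of the next attempt, which swallows it at once. If it stays on the left, then $L$ remains above its value at $t$. The two sets of times are a stable regenerative set and the time reversal of an independent one, with indices adding up to $1$. Such sets do not intersect \cite{Ha}. This proves the first claim.

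Suppose that a path of length $o(\sqrt\ell)$ joins a vertex as in the statement to $D'$. It changes component only through deleted edges. Between two of these it crosses one piece, from a boundary vertex to another. These two vertices have asymptotically the same level. This is clear for a microscopic piece, and follows from Lemma \ref{dist}(v) for a macroscopic one. So the continuum positions of the deleted edges of the path converge, along a subsequence, to a connected set that joins the starting point to $\overline{D'}$. During a block, $\eta$ stays in the convex hull of the sides. By Lemmas \ref{tips} and \ref{sides}, our set is covered by $\vp^{-C\delta}$ sets of diameter $\vp^c$, for arbitrarily small $\vp$. It is therefore a point, which is a contradiction.

It follows that $\cR$ contains all the faces incident to a slightly enlarged arc, with probability tending to one. Since the boundary has no macroscopic pinch point, these faces connect the two sides of $\mathsf A$.
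\end{proof}

Fix $r_0$ such that $\P(X=\infty)<p_0$ for free rounds with $r\ge r_0$. Let $K_0$ be a large constant, depending on $r_0$. Define
$$
K(r_*)=\min\big\{K\ge K_0:\ \P(X>K)\le p_0\text{ for all free rounds with }r_0\le r\le r_*\big\}.
$$
In the rest of this section $K=K(r_*)$. \emph{No constant depends on $r_*$ or on $K$.}

A round is \emph{successful} if three conditions hold: $X\le K$; the gasket faces in $\cR$ have degree at most $a_0r$; and the gasket vertices of $\cR$ are within distance $a_0\sqrt r$ of its boundary. By Lemma \ref{dist}(iii), we can fix $a_0$ so that a free round fails with probability at most $2p_0$.

\subsection{Covering the boundary by arches}

Let $y$ be a boundary point of a collared disk. An \emph{arch} over $[y-r,y+r]$ is a family of paths of extremal length at most $K$, each joining the boundary on the left of this arc to the boundary on its right. It is \emph{$(s,t)$-local} if two conditions hold. Its paths end within $s$ of $y$ along the boundary. They only visit the collar and gasket faces of degree at most $a_0s$, all within graph distance $t\sqrt s+1$ of $y$. An arch is \emph{proper} if it uses the collar only through the flaps. For $r<r_0$, the flat collar provides an arch with $s=4r$, since $K\ge K_0$.

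\begin{proposition}\label{cover}
For a disk of size $p\le r_*$ there is a variable $Y\ge1$, with all moments bounded, such that the following holds. For each dyadic boundary arc $J$ of level $j\ge4$, the concentric arc $3J$ is covered by at most $Y2^{\delta j/4}$ arcs carrying $(|J|/8,Y2^{\delta j/4})$-local arches, where $|J|$ counts edges. If $\cR_J$ is the union of their paths, then each point belongs to at most $Y2^{\delta j/4}$ of the sets $\cR_J$ of level $j$. For fixed $j$, these arches are proper with probability tending to one as $p\to\infty$.
\end{proposition}

If $p/r_*$ is merely bounded, the same holds, by first subdividing the long arcs.

\begin{proof}
\emph{One point.} Let $r\ge r_0$, and perform rounds in succession, starting from $[y-r,y+r]$. Each new round uses an arc of length $r'$ that contains all the boundary created so far. A successful round gives an arch over the initial arc. We stop at the first peeling step that makes $r'$ exceed $s/4$. For free rounds with arc lengths $r_1,r_2,\dots$, \eqref{contraction} gives
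$$\E[r_{i+1}^b\,;\text{ at most $M$ of the first $i$ rounds succeed}]\le C_M\,i^M2^{-i}r^b .$$
Summing over $i$, we get
\begin{equation}\label{one}
\P(\text{at most $M$ successful rounds are completed before we stop})\le C_M(r/s)^b .
\end{equation}
This remains true in any disk of perimeter at least $8s$. Indeed, before the last step the weight is bounded. The probability that a step displaces $(L,R)$ by more than $s'\le s$ is at most $Cs'^{-\theta}$, which is the order of the same probability for the free walk. By Lemma \ref{dist}(i), applied to the unexplored parts before and after the round, the arch is $(s,t)$-local except with probability $C_mt^{-m}\log(s/r)$.

\emph{Several points.} Call $y$ \emph{$(r,s)$-bad} if $[y-r,y+r]$ carries no $(s,t)$-local arch. Let $S$ be a finite set of boundary points. We claim that the probability that $S$ contains $2M$ bad points at mutual distances at least $8s$ is at most
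\begin{equation}\label{several}
\big(C\,\#S\,(r/s)^b\big)^M+C_{m,M}(\#S)^Mt^{-m}\log(s/r).
\end{equation}
Run the above exploration at one of the points. Only its last step can affect the window of length $8s$ around another point, by deleting a bridge whose other side lies there. This concerns at most one window. Every other window remains on the boundary of one unexplored component, which is a disk, and an arch in that disk is an arch in the original one. So among $2M$ bad points we can explore $M$ in succession, each with its window intact. A union bound over the sequences of $M$ points and \eqref{one} give \eqref{several}.

\emph{Counting.} Let $s_i=t^{-i}|J|/8$. Let $S_i$ be the set of $(s_i,s_0)$-bad points in the grid of mesh $s_i$ on $3J$. Each point of $S_{i+1}$ is within $s_i$ of $S_i$. Since $b>1$, we can fix an integer $i_0$ with $i_0-b(i_0-1)\le-1$. Apply \eqref{several} to the grid of mesh $s_{i+i_0}$ in an arc of length $3s_i$, with $s=s_{i+1}$. Except with probability $C_Mt^{-M}$, the points of $S_{i+i_0}$ in this arc are covered by $CM$ arcs of length $s_{i+1}$.

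Given $m$, choose $i_1$ so large that $\P(S_{i_1}\ne\emptyset)\le C_mt^{-m}$, using \eqref{one}. Then choose $M=m+i_1$. Except with probability $C_mt^{-m}$, we have $\#S_i\le(CM)^{i_1}t^{i_0}$ for all $i\le i_1$. The grid points that are not bad, but are close to a bad point of the previous grid, then provide a cover of $3J$ by $C_mt^{i_0+1}$ arches. These arches are proper as soon as $s_{i_1}\ge r_0$.

Take for $t$ a small power of $Y2^{\delta j}$, and sum over $J$ and $j$. The overlap bound follows from locality and Lemma \ref{dist}(ii). Below the lattice scale it is clear.
\end{proof}

Let $g$ map the collared disk conformally onto $\overline\D$, with the three-point normalization. The inverse of its boundary values defines an element $\chi\in\mathcal X$. A point lies in the regions of at most two rounds, so $M$ successful rounds give a family of paths of extremal length at most $2K/M$. A union bound in \eqref{one} and the length-area inequality then show that
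\begin{equation}\label{equi}
\max_{J\text{ of level }j}\ \diam g(J)/\sqrt K\longrightarrow0\quad\text{in probability, as $p\to\infty$ and then $j\to\infty$.}
\end{equation}

\subsection{Boundary values}

Let $u$ be a piecewise smooth function on the surface. In each arch of $J$, choose a path along which $\int|\nabla u|\le2(K\cE(u;\cR_J))^{1/2}$. Keep a minimal subfamily of paths that still pass over all of $3J$. Consecutive ones have interlaced endpoints, so their union $T_J$ is connected. We call it the \emph{roof} of $J$.

The roof separates $3J$ from the boundary outside $4J$, and it meets every sub-arc of $3J$ of length $|J|/4$. Hence it meets the roofs of the neighbours and of the children of $J$. Let $u_J$ be a value of $u$ on $T_J$, and let $o_J$ be the oscillation of $u$ on $T_J$. After replacing $Y$ by $CY^3$, we have for every set $\mathcal J$ of arcs of level $j$
\begin{equation}\label{roofs}
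\sum_{J\in\mathcal J}o_J^2\le Y2^{\delta j}\,K\,\cE\Big(u;\bigcup_{J\in\mathcal J}\cR_J\Big).
\end{equation}

Let $U_j$ be the step function equal to $u_J$ on each $J$ of level $j$. Put $\sigma=1/2-\delta$, and let $[\,\cdot\,]_I$ be the $H^\sigma$ seminorm on an arc $I$ rescaled to unit length. A step function of level $j$ has $H^\sigma$ norm at most $C2^{\sigma j}$ times its $L^2$ norm. By \eqref{roofs}, $U_j$ converges to a function $U$. For an arc $I$ of relative length $\vp$,
\begin{equation}\label{trace}
[U]_I^2\le CY\vp^{-\delta}\,K\,\cE(u;\mathcal N_I),
\end{equation}
where $\mathcal N_I$ consists of the faces and the part of the collar within graph distance $CY\vp^{1/2-\delta}\sqrt p$ of $I$.

If $I$ is an arc of a continuum boundary, then $\cV(I)$ dominates the squared $H^{1-\sigma}$ seminorm of its parametrization. So $\int_IU\omega$ is defined by duality for every smooth $1$-form $\omega$. It is additive in $I$, because $\sigma<1/2$. Writing $\bar U_I$ for the mean of $U$ on $I$, we have
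\begin{equation}\label{young}
\Big|\int_I(U-\bar U_I)\,\omega\Big|\le C\,[U]_I\,\Big(\cV(I)^{1/2}\sup_I|\omega|+\cV(I)\,\mathrm{Lip}(\omega)\Big).
\end{equation}
Green's formula $\oint_{\partial D}\omega=\int_Dd\omega$ holds when $\cV(D)<\infty$, by polygonal approximation.

\section{Limits of functions with bounded energy}

We treat two situations together. In both, $|u|\le1$ and $K\cE(u)$ is bounded.
\begin{enumerate}[(A)]
\item \emph{The function $K(\cdot)$ is unbounded.} Choose record values $r=r_*\to\infty$, so that $\P(X\ge K)\ge p_0$ for a free round. Take $\ell/r$ close to a large constant, as in Lemma \ref{separation}, so that $X\ge K$ with probability at least $p_0/2$. On this event, let $u$ be the potential on $\cR$ equal to $0$ on the left flaps and to $1$ on the right flaps, along their outer sides. Its energy is $1/X$. Off this event, let $u=0$. Let $O\subset\overline\D$ be a connected relatively open neighbourhood of $\mathsf A$, at positive distance from $D'$. Only the nodes outside $D'$ are considered.
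\item \emph{The function $K(\cdot)$ is bounded.} Let $K$ be its supremum, $u=\Phi_\ell$ and $O=\overline\D$.
\end{enumerate}

Consider the countable family of disks formed by the nodes and by the unexplored parts at the endpoints of blocks. To each of them we attach the variables $Y$, $u_J$, $o_J$. To each node we attach $m_v=K\cE(u;v)$, and to each loop its map $\chi_\fc$. Here a piece includes its flaps and a loop includes its collar. We pass to a subsequential limit in law as $\ell\to\infty$, jointly with the continuum, and keep the same notation.

The arches of a fixed level are eventually proper, so they lie in the actual surface. In the limit we thus get a function $U$ on the boundary of each disk, which satisfies \eqref{trace}. In case (A), Lemma \ref{separation} ensures that this makes sense on the parts of the boundaries near $\overline O$.

These functions agree on common arcs. For two nested disks, this is because their roofs over a common arc intersect. For the two sides of a loop, the collars are available, so \eqref{roofs} holds at all levels. The boundary values of $u$ on the two collars differ by $O(\ell^{-1/2})$ in $L^2(\T)$.

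By \eqref{sums} and the moments of $Y$, we have $Y_v\le C(1+x_v^{-\delta})$ for all the nodes of Lemma \ref{nodes}. Also $[U]_{\partial v}^2\le CY_vm_v$, and $\sum m_v\le C$ over disjoint nodes.

\subsection{A Stokes formula}

\begin{proposition}\label{stokes}
Let $v$ be a node that is not contained in a loop of generation $\bar k$. Let $\omega$ be a smooth $1$-form, supported in $O$ if $v=\D$. Then
$$\oint_{\partial v}U\omega=\sum_\fc\oint_{\partial\fc}U\omega,$$
where the sum is over the outermost loops inside $v$.
\end{proposition}

\begin{proof}
For a family of disjoint nodes, \eqref{young}, Lemma \ref{nodes} and the Cauchy--Schwarz inequality give
\begin{equation}\label{tail}
\sum_{v'}\Big|\oint_{\partial v'}U\omega\Big|\le C\Big(\int_{\bigcup v'}d_{\bar k}^{-C\delta}\Big)^{1/2}.
\end{equation}

Consider the stage of $v$, and follow $\oint_{\partial D_t}U\omega$ from block to block. A large jump decreases it by exactly the integral around the corresponding child. The rest of the decrease over a block is the integral over its first side minus the integrals over its later sides. Subtract from $U$ its mean on the first side. By Green's formula, this changes the total by at most $C$ times the area of the children of length at most $4\vp$, which tends to $0$.

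The sides of a block overlap, so their means differ by at most $C$ times their seminorms. By \eqref{young}, what remains is at most
$$
C\Big(\sum_{\text{sides}}[U]_I^2\Big)^{1/2}\Big(\sum_{\text{sides}}\cV(I)\Big)^{1/2},
$$
where only the blocks that meet the support of $\omega$ count. W.h.p.\ all the variables $Y$ involved are at most $\vp^{-\delta/2}$. By Lemma \ref{tips}, the sets $\mathcal N_I$ then overlap at most $\vp^{-C\delta}$ times. So \eqref{trace} bounds the first sum by $\vp^{-C\delta}$. The second is at most $\vp^c$ by Lemma \ref{sides}.

Letting $\vp\to0$, we find that $\oint_{\partial v}U\omega$ is the sum of the integrals around the children of $v$. Iterate this in the pieces. The area of the pieces left after $j$ stages tends to $0$, so their contribution vanishes by \eqref{tail}.
\end{proof}

\subsection{Sobolev regularity}

We now take a second subsequential limit in law, as $\bar k\to\infty$. The bounds of Section \ref{sec:arches} are uniform in $\bar k$. In \eqref{tail} we may replace $\bar k$ by the generation of the loops considered. So Proposition \ref{stokes} holds in the limit for every node.

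\begin{proposition}\label{sobolev}
In this limit there is a function $F\in W^{1,4/3}_{\mathrm{loc}}(O\cap\D)$, with $|F|\le1$, such that
\begin{equation}\label{weak}
\oint_{\partial v}U\omega=\int_vd(F\omega)
\end{equation}
for every node $v$ with closure in $\D$ and every smooth $\omega$ supported in $O$.
\end{proposition}

\begin{proof}
We first work with $\bar k$ fixed. On each loop $\fc$ of generation $\bar k$, let $F_{\bar k}$ be the mean of $U$ on $\partial\fc$. Let $G_{\bar k}$ be the constant $1$-form on $\fc$ such that $\int_\fc G_{\bar k}\wedge\omega=\oint_{\partial\fc}U\omega$ for all constant $\omega$. By \eqref{young},
$$
|G_{\bar k}|^2\le C\,\frac{m_\fc}{\Leb(\fc)}\,\psi,\qquad\text{where }\psi=\frac{Y_\fc\cV(\fc)}{\Leb(\fc)}\text{ on }\fc .
$$
These loops were filled independently of the continuum, so $Y_\fc$ has bounded moments given the continuum as soon as $x_\fc\le1$. By Lemma \ref{whitney}, Jensen's inequality and Lemma \ref{typical}(i), the $L^2$ norm of $\psi$ on compact sets is tight in $\bar k$. Since $\sum m_\fc\le C$, H\"older's inequality shows that the local $L^{4/3}$ norms of $G_{\bar k}$ are tight.

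The bound on $\psi$ also shows that $\sum\cV(\fc)^2/\Leb(\fc)$ is tight, so $\max\cV(\fc)\to0$ on compact sets. For a general $\omega$, \eqref{young} gives
$$
\oint_{\partial\fc}U\omega=\int_\fc(F_{\bar k}\,d\omega+G_{\bar k}\wedge\omega)+O\big((Y_\fc m_\fc)^{1/2}\cV(\fc)\big).
$$
The errors add up to at most $C(\int\psi)^{1/2}\max\cV(\fc)^{1/2}$, which tends to $0$. Sum over $\fc\subset v$, use Proposition \ref{stokes}, and take weak limits $F$ and $G$. For $v=\D$ and $\omega$ with compact support in $O\cap\D$, we obtain $G=dF$. For the other nodes we obtain \eqref{weak}.
\end{proof}

The next lemma recovers $U$ from $F$.

\begin{lemma}\label{recover}
Let $\fc$ be a loop with closure in $O$ and diameter $\varrho$. Let $\fa$ be an affine function and let $\epsilon>0$. Then
$$
\|U-\fa\circ z_\fc\|_{L^1(\T)}\le\epsilon\big(m_\fc^{1/2}+\varrho|\nabla\fa|\big)+\frac{C_\epsilon(\fc)}{\varrho^2}\int_\fc\big(|F-\fa|+\varrho|\nabla(F-\fa)|\big).
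$$
For fixed $z$, the constants $C_\epsilon(\fc_k(z))$ are tight in $k$.
\end{lemma}

\begin{proof}
Put $V=U-\fa$ on every boundary. Let $v$ range over the pieces left in $\fc$ after $j$ stages. The running infima of $L$ and $R$ decrease only by jumps, so almost every point of $\partial\fc$ lies on one of the curves $\partial v$. Apply \eqref{weak} and \eqref{young} to an affine form $\omega$ that vanishes at a point of $v$ and such that $d\omega$ is the area form. This gives
$$
\Leb(v)\,|\bar V_{\partial v}|\le C\cV(v)[V]_{\partial v}+C\int_v\big(|F-\fa|+\varrho|\nabla(F-\fa)|\big).
$$
Moreover $[V]_{\partial v}^2\le CY_vm_v+C|\nabla\fa|^2\cV(v)$. By Lemma \ref{nodes} and the Cauchy--Schwarz inequality,
$$
\sum_v\frac{x_v}{x_\fc}\Big(1+\frac{\cV(v)}{\Leb(v)}\Big)[V]_{\partial v}\le C(\fc)\Big(\sum_v(x_v/x_\fc)^{2-C\delta}\Big)^{1/2}\big(m_\fc^{1/2}+\varrho|\nabla\fa|\big).
$$
The sum on the right tends to $0$ as $j\to\infty$, by \eqref{sums}. Take $j$ large, and keep finitely many pieces that cover all but a small fraction of $\partial\fc$. On the remaining part, use the Cauchy--Schwarz inequality and $\|V\|_{L^2}\le\|V\|_{L^1}+C[V]_{\partial\fc}$. This proves the inequality.

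The choices that we made depend on scale-invariant geometric quantities and on $\sup_vY_v(1\wedge x_v/x_\fc)^\delta$. The former are tight by Lemma \ref{typical}(ii). The latter is tight by (L) and Lemma \ref{typical}(iii).
\end{proof}

\subsection{The Cauchy--Riemann equations}

\begin{proposition}\label{CR}
In case (A), $F$ is constant. In case (B), $F$ is holomorphic, and $m_\fc\ge2K\int_\fc|F'|^2$ for every loop.
\end{proposition}

\begin{proof}
\emph{Step 1: roofs and harmonic measure.} Consider a discrete loop $\fc$, with its uniformizing map $g$, and a level $j$. The roof $T_J$ joins the two ends of an arc $J^*$ with $J\subset J^*\subset4J$. Let $l_J$ be the length of $g(J^*)$ and let $B_J$ be its $2l_J$-neighbourhood in $\D$. The function $(|u\circ g^{-1}-u_J|-o_J)_+$ vanishes on a connected subset of $B_J$ of diameter at least $cl_J$. By the Poincar\'e and trace inequalities, its mean on $g(J^*)$ is at most $C\cE(u\circ g^{-1};B_J)^{1/2}$.

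The arcs $J^*$ have bounded overlap, so $\sum l_J\le C$ and $\sum l_J{\bf 1}_{B_J}\le C\max l_J$. Writing $\hat u$ for the boundary values of $u\circ g^{-1}$, we obtain
\begin{equation}\label{harm}
\|\hat u-U_j\circ\chi_\fc\|_{L^1}\le C\max_Jo_J+C\Big(\frac{m_\fc}K\max_Jl_J\Big)^{1/2}.
\end{equation}
In case (A) the last term vanishes as $\ell\to\infty$. In case (B) it is $o(m_\fc^{1/2})$ as $j\to\infty$, by \eqref{equi}. In both cases, the integral of $\hat u$ against $e^{2i\pi j's}$ vanishes in the limit, for each $j'\ge1$. In case (A) this is because the energy of $u$ tends to $0$. In case (B) it is Cauchy's theorem.

The arches of level at least $j$ avoid the loops longer than $C2^{-j}x_\fc$. Let $m_{\fc,j}$ be $m_\fc$ minus the sum of $m_{\fc'}$ over the outermost loops $\fc'$ inside $\fc$ which are that long. By \eqref{roofs}, for every $J$ of level $j$,
\begin{equation}\label{layer}
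o_J+|u_J-\bar U_J|\le C\big(Y_\fc2^{\delta j}m_{\fc,j}\big)^{1/2}.
\end{equation}

\emph{Step 2: zooming in.} The functions $\rho_k(z)=m_{\fc_k(z)}/\Leb(\fc_k(z))$ form a non-negative supermartingale for Lebesgue measure. They converge almost everywhere to some $\rho\in L^1$, and $m_\fc\ge\int_\fc\rho$ for every loop.

For almost every $z\in O$, the following two facts hold. The means of $|\rho-\rho(z)|$ and $|\nabla F-\nabla F(z)|$ on $\fc_k(z)$ tend to $0$. The function $F$ is differentiable at $z$ in the $L^1$ sense, with an affine approximation $\fa(w)=F(z)+A(w-z)+B\overline{(w-z)}$.

Take $\fc=\fc_k(z)$, of diameter $\varrho$, and let $k\to\infty$. By Lemma \ref{recover}, $\|U-\fa\circ z_\fc\|_{L^1}=o(\varrho)$ in probability. The quantity $m_{\fc,j}$ is at most $o(\varrho^2)$ plus $\rho(z)$ times the area of the short loops. By Lemmas \ref{nodes} and \ref{typical}, this area is at most $2^{-cj}\varrho^2$ times a tight variable. The variables $Y_\fc$ and the rescaled curves $z_\fc$ are tight, and \eqref{equi} holds uniformly in $k$, by (L) and Lemma \ref{typical}. Letting $k\to\infty$ and then $j\to\infty$ in \eqref{harm} and \eqref{layer}, we find that
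\begin{equation}\label{blow}
\|\hat u-\fa\circ z_\fc\circ\chi_\fc\|_{L^1}=o(\varrho)\quad\text{in probability},
\end{equation}
where the limits in $\ell$ and $\bar k$ are taken first.

\emph{Step 3: isotropy.} By Step 1 and \eqref{blow}, every subsequential limit of the rescaled pair $(z_\fc,\chi_\fc)$ satisfies $Aa_{j'}+Bb_{j'}=0$ for all $j'$. By \eqref{xi}, on the set $\{\nabla F\ne0\}$ we have $A\ne0$, and $\xi_k\to B\bar A/(|A|^2+|B|^2)$ in measure.

On the other hand, Lemma \ref{isotropy} applies by (L). Being uniform in the marking, it survives the limits in $\ell$ and $\bar k$. So the bounded functions $\xi_k$ tend weakly to $0$, in probability. Hence $B=0$ almost everywhere, and $F$ is holomorphic. In case (A) it is real, hence constant.

In case (B), suppose that $F'(z)\ne0$. By \eqref{blow}, the rescaled functions $\hat u$ converge along subsequences to the boundary values of $F'(z)$ times a Riemann map of the limiting loop. The Dirichlet energy is lower semicontinuous, so $\rho\ge2K|F'|^2$.
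\end{proof}

\section{Proof of the main theorem}

\begin{proposition}
The function $K(\cdot)$ is bounded.
\end{proposition}

\begin{proof}
Otherwise we are in case (A), and $F$ is a constant. By Proposition \ref{stokes} and \eqref{weak}, $\oint_{\partial\D}U\omega=F\oint_{\partial\D}\omega$ for every $\omega$ supported in $O$. The roofs end on the outer sides of flaps. So, with probability at least $p_0/2$, we have $U=0$ on an arc of $O\cap\partial\D$ on the left of $\mathsf A$, and $U=1$ on such an arc on its right. Then $F=0$ and $F=1$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We are in case (B). The law of the discrete object does not depend on $\bar k$. It therefore suffices to identify the limit when $\ell\to\infty$ and then $\bar k\to\infty$, along our subsequences.

\emph{The boundary.} On $\partial\D$, the function $U$ is the limit of the boundary values of $\Phi_\ell$. It is a monotone map of the circle that preserves each third. By Proposition \ref{stokes} and \eqref{weak},
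$$\oint_{\partial\D}U\varphi\,dz=\int_\D F\,\bar\partial\varphi\,d\bar z\wedge dz$$
for every smooth $\varphi$. Taking $\varphi=z^j$ shows that $U$ is the boundary value of a bounded holomorphic function. So $U$ has no jumps, it is a M\"obius map, and it is the identity. Taking $\varphi=\bar z^j$ now shows that $F(z)=z$. By monotonicity, the boundary curve converges uniformly. By Lemma \ref{recover} with $\fa=F$, we have $U=z_\fc$ on every loop.

\emph{The loops.} The total energy of $\Phi_\ell$ is $2\pi$, and each generation has full area. So Proposition \ref{CR} forces $m_\fc=2K\Leb(\fc)$ for every loop. Fix a loop $\fc$. It has roofs on its inner side. It also has roofs all around its outer side. To see this, take an unexplored part of spread size that contains it, re-root the gasket of that part at the face of $\fc$, and use Lemma \ref{dist}(v) and Proposition \ref{cover}. Arches of high level avoid the former root face, whose degree is macroscopic.

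On both sides, the arches of level at least $j$ avoid the long loops. By Lemma \ref{nodes}, they carry an energy at most $C2^{-cj}$ in the limit. By \eqref{roofs}, $\max o_J\le C2^{-c'j}$ at level $j$.

Let $J$ have level $j$. Choose a point in each of its two neighbours, and consider the chains of roofs of all higher levels above these points, on both sides of the loop. By \eqref{roofs} and averaging, we can choose the points so that $\Phi_\ell$ oscillates by at most $C2^{-c'j}$ along these chains, and along the two segments that cross the loop there. Together with the roofs of level $j$, these sets contain a closed curve on which $\Phi_\ell$ oscillates by at most $C2^{-c'j}$.

This curve surrounds one of the two arcs of the loop between the chosen points. By the maximum principle, the image of that arc is small. Since $U=z_\fc$, it must be the arc that contains $J$. So the images of the loop are asymptotically equicontinuous, and they converge uniformly to $z_\fc$.

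The lengths converge by construction. The ranks also agree. Indeed, by the two additive martingales and \eqref{sums}, the small pieces and the pieces left after many stages are unlikely to contain a gasket face of macroscopic degree.

\emph{The measure.} Under $\P^{(p)}$, the expected number of vertices is equivalent to $Cp^2$, and the number of vertices divided by its mean converges in law to a variable of mean one \cite{Budd,ADH}. The loops of generation $\bar k$ therefore have limiting masses $x_\fc^2\mathsf V_\fc$, with i.i.d.\ factors $\mathsf V_\fc$ of mean one. Since $\E\sum x_\fc^2=1$, they carry all the mass. The normalized quantum areas of these loops are of the same form.

As $\bar k\to\infty$ we have $\max x_\fc\to0$. By the weak law of large numbers, the discrete mass inside any fixed loop converges to its normalized quantum area. The loops converge uniformly, and the diameters of those of generation $k$ tend to $0$ as $k\to\infty$. Hence $\mu_\ell$ converges weakly to $\mu/\E\mu(\D)$.
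\end{proof}

\end{document}
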